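\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,times}
\allowdisplaybreaks[4]
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\Ric}{\mathrm{Ric}}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}
\newcommand{\sub}[2]{\par\vspace{6pt}\noindent{\bf #1. #2.}\ }

\begin{document}

\title{\LARGE\bf Nonlinear instability of rotating black holes under perturbations by a massive scalar field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every Kerr black hole with $0<|a|<M$ is a nonlinearly unstable solution of the Einstein--Klein--Gordon system, for every mass $\mu>0$ of the scalar field. There are smooth initial data, satisfying the constraints and arbitrarily close to the Kerr data, from which a scalar field of fixed size develops in the exterior region in logarithmic time. The proof uses two linear results. First, the exponential growth of the scalar and tensor wave semigroups on Kerr is determined by their eigenvalues. Second, the Klein--Gordon equation on a rotating subextremal Kerr background has growing modes for every mass.
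\end{abstract}

\noindent{\it AMS math.~classification (2020):} 83C57, 83C05, 35B35, 35L72, 47D06.

\section{Introduction}

\sub{1.1}{The initial value problem}
A real scalar field $\phi$ of mass $\mu>0$, coupled to a Lorentzian metric $g$ in four dimensions, obeys the Einstein--Klein--Gordon system
\begin{equation}\label{EKG}
\Ric(g)=d\phi\otimes d\phi+\tfrac12\mu^2\phi^2g,\qquad \Box_g\phi=\mu^2\phi .
\end{equation}
Initial data consist of the two fundamental forms of a spacelike hypersurface, the field $\phi$ and its normal derivative. If they satisfy the constraint equations, they have a unique maximal globally hyperbolic development \cite{CG}. Every vacuum spacetime solves \eqref{EKG} with $\phi=0$. We ask whether the Kerr black holes are stable in this larger class.

\sub{1.2}{The Kerr solution and the perturbation equations}
Fix $0<a<M$; the sign of $a$ is a matter of orientation. Put $\Delta=r^2-2Mr+a^2$, with roots $r_-<r_+$, and $\varrho^2=r^2+a^2\cos^2\theta$. In ingoing coordinates $(v,r,\theta,\varphi)$ the Kerr metric $\hat g$ is given by
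\begin{equation}\label{kerr}
\varrho^2\hat g^{-1}(\xi,\xi)=\Delta\xi_r^2+2\xi_r\bigl((r^2+a^2)\xi_v+a\xi_\varphi\bigr)+\mathcal K,\qquad
\mathcal K=\xi_\theta^2+\Bigl(a\sin\theta\,\xi_v+\frac{\xi_\varphi}{\sin\theta}\Bigr)^2 .
\end{equation}
We work in the Kerr--Schild coordinates
\[
t=v-r,\qquad x_1+ix_2=(r+ia)e^{i\varphi}\sin\theta,\qquad x_3=r\cos\theta .
\]
In these coordinates $\hat g$ is independent of $t$ and has determinant $-1$. It differs from the Minkowski metric by $O(r^{-1})$, and its derivatives are $O(r^{-2})$. The level sets of $t$ are uniformly spacelike. We fix $r_0\in(M,r_+)$ and pose data on $\Sigma=\{x\in\R^3;\ r\ge r_0\}$, which reaches slightly inside the horizon $r=r_+$.

Write $g=\hat g+h$ and introduce the gauge one-form
$W_\alpha=g_{\alpha\beta}g^{\gamma\delta}(\Gamma^\beta_{\gamma\delta}-\hat\Gamma^\beta_{\gamma\delta})$. The perturbation $u=(h,\phi)$ will be found from the reduced equations
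\begin{equation}\label{red}
\Ric(g)_{\alpha\beta}-\nabla_{(\alpha}W_{\beta)}=\partial_\alpha\phi\,\partial_\beta\phi+\tfrac12\mu^2\phi^2g_{\alpha\beta},\qquad \Box_g\phi=\mu^2\phi .
\end{equation}
This is a quasilinear wave system with principal part $g^{\alpha\beta}\partial_\alpha\partial_\beta u$. By the Bianchi identity, its solutions satisfy
\begin{equation}\label{Weq}
\Box_gW_\alpha+\Ric(g)_\alpha{}^\beta W_\beta=0 .
\end{equation}
They solve \eqref{EKG} if $W=0$.

\sub{1.3}{Earlier work on the stability of Kerr}
Without a massive field the picture is one of stability. Massless scalar waves decay in the whole range $|a|<M$ (Dafermos, Rodnianski and Shlapentokh-Rothman \cite{DRS}). The linearized vacuum equations have no growing modes (H\"afner, Hintz and Vasy \cite{HHV} for small $a$; Andersson, H\"afner and Whiting \cite{AHW} for $|a|<M$). Nonlinear vacuum stability for small $a$ was proved by Klainerman and Szeftel \cite{KS}, together with Giorgi \cite{GKS}.

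A mass term changes this picture. Waves scattered by a rotating hole can be amplified, and Press and Teukolsky \cite{PT} observed that confining them would produce a ``black hole bomb''. That the mass of the field provides such confinement was argued by Damour, Deruelle and Ruffini \cite{DDR}, Zouros and Eardley \cite{ZE} and Detweiler \cite{De}. The first proof is due to Shlapentokh-Rothman \cite{SR}. For each rotating subextremal Kerr metric he found an open set of masses, close to the numbers $am/(2Mr_+)$ with $m\in\mathbb N$, for which the \emph{linear} equation has growing modes. Related linear results are in \cite{Do,Mo}.

For the coupled system, the closest result is that of Chodosh and Shlapentokh-Rothman \cite{CS}. For certain masses they constructed time-periodic solutions with a complex field which bifurcate from Kerr. This rules out asymptotic stability, but these solutions remain close to Kerr for all time. Nonlinear growth of a massive vector field has been seen numerically \cite{EP}. To our knowledge, it has not been proved for any mass that small perturbations of Kerr in \eqref{EKG} can fail to stay small.

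\sub{1.4}{Methods for passing from spectral to nonlinear instability}
Abstract criteria such as that of Shatah and Strauss \cite{SS} need a nonlinearity that loses no derivatives, so they do not apply to \eqref{red}. Moreover, the growth of a hyperbolic semigroup need not be determined by the spectrum of its generator \cite{KT}.

Galdi and Neustupa \cite{GN} met both difficulties in the viscous flow past a rotating body, and we follow their plan. They show that the linearized semigroup differs by a compact operator from one without exponential growth. Its growth rate $\Lambda$ is therefore attained at an eigenvalue, and Duhamel's formula can be used with an exponent between $\Lambda$ and $2\Lambda$. They then split the solution into a part estimated by the semigroup and a part estimated by the energy method.

In \cite{GN} both steps rest on viscous smoothing, which is absent here. We obtain the compactness from geometric optics, in the spirit of Koch and Tataru \cite{KT} and Lebeau \cite{Le}. For tensors we also use Hintz's observation \cite{Hi} that parallel transport along null geodesics has a triangular structure. For the splitting we use Grenier's high-order approximate solutions \cite{Gr}. We solve from $t=-\infty$, as Duyckaerts and Merle \cite{DM} do in the construction of threshold solutions; see also \cite{DHR}. This last device takes care of the constraints as well.

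\sub{1.5}{Results of this paper}
For all $0<a<M$ and $\mu>0$ we construct a smooth solution of \eqref{EKG} with $\phi\not\equiv0$ which tends to Kerr exponentially as $t\to-\infty$. Its slices give arbitrarily small perturbations whose developments reach a fixed distance from \emph{every} vacuum spacetime. This distance is measured by an eigenvalue of the Ricci tensor, so it cannot be removed by changing coordinates or Kerr parameters. The statement is Theorem~\ref{T3}. It concerns particular data and says nothing about the final state of the instability.

Theorem~\ref{T1} shows that the exponential growth of the linearized semigroups is determined by eigenvalues. Theorem~\ref{T2} extends the existence of growing modes from the masses of \cite{SR} to all masses. Apart from standard theory, the proofs use one outside result, the mode stability of \cite{AHW}, stated in subsection 2.7.

\section{The linearized operators and the operator form of \eqref{red}}

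\sub{2.1}{Notation}
Tensors are identified with their components in the coordinates $(t,x)$, and $|\cdot|$ is the Euclidean norm. The letters $c,C$ denote positive constants which may depend on $M,a,\mu,r_0$ and the Sobolev index.
\begin{itemize}
\item[$\circ$] For integers $s\ge1$, $\cH^s=H^s(\Sigma)\times H^{s-1}(\Sigma)$, with norm $\|\cdot\|_s$, and $\cH^\infty=\bigcap_s\cH^s$. No boundary condition is imposed, and functions in $C_c^\infty(\Sigma)$ need not vanish on $\partial\Sigma$. Spaces are complexified when spectra are discussed.
\item[$\circ$] We write $U=(u,\partial_tu)$, and $\|U\|_{s;\,r\ge R}$ for the norm over $\{r\ge R\}$.
\item[$\circ$] With $\hat\Box=\hat\nabla^\alpha\hat\nabla_\alpha$, we define on functions, one-forms and symmetric two-tensors
\[
P_0=\hat\Box-\mu^2,\qquad P_1=\hat\Box,\qquad (P_2h)_{\alpha\beta}=\hat\Box h_{\alpha\beta}+2\hat R_\alpha{}^\gamma{}_\beta{}^\delta h_{\gamma\delta}.
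\]
The linearization of \eqref{red} at $u=0$ is the decoupled system $P_2h=0$, $P_0\phi=0$.
\end{itemize}

\sub{2.2}{The semigroups}
By \eqref{kerr},
\[
\varrho^2\hat g^{rr}=\Delta,\qquad \varrho^2\hat g^{rt}=2Mr,\qquad \varrho^2\hat g^{tt}=-\varrho^2-2Mr .
\]
Hence, for small $c>0$, the covector $dr+c(r_+-r)\,dt$ is timelike for $r_0\le r<r_+$ and lies in the cone opposite to $dt$. Thus $(r_+-r)e^{-ct}$ increases along future causal curves in this region. In particular, no causal curve enters through $r=r_0$.

The forward Cauchy problem for $P_ju=0$ on $\Sigma$ is therefore well posed without boundary conditions: one extends the coefficients and the data to $\R^3$, solves, and restricts. This defines $C_0$--semigroups $e^{t\cL_j}$ on each $\cH^s$. The energy inequality on domains of dependence gives
\begin{equation}\label{dod}
\|e^{\tau\cL_j}U\|_s\le Ce^{C\tau}\|U\|_{s;\,r\ge r(\tau)},\qquad r(\tau):=r_+-(r_+-r_0)e^{-c\tau}.
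\end{equation}

\sub{2.3}{The operator form and its basic estimates}
Solving \eqref{red} for $\partial_t^2u$, we obtain
\begin{equation}\label{op}
\frac{dU}{dt}=\cL U+\cN(U),\qquad \cL=\cL_2\oplus\cL_0 .
\end{equation}
The term $\cN(U)$ is defined for small $\|U\|_3$. It is a smooth function of $x$ and $(u,\partial u,\partial_x\partial u)$, vanishing to second order at $0$, with bounded derivatives in $x$. Since $H^{s-1}$ is an algebra for $s\ge3$,
\begin{equation}\label{N}
\|\cN(U)-\cN(V)\|_s\le C\bigl(\|U\|_{s+1}+\|V\|_{s+1}\bigr)\|U-V\|_{s+1}
\end{equation}
for $U,V$ small in $\cH^3$ and in a bounded subset of $\cH^{s+1}$.

The boundary $r=r_0$ remains a spacelike outflow boundary for small $h$, so the classical local theory \cite{HKM} applies to \eqref{op}. Data in $\cH^s$, $s\ge3$, that are small in $\cH^3$ launch a unique solution. It continues, and stays in $\cH^s$, as long as $\|U\|_3$ stays small.

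We also need the usual energy estimate for differences. There are small numbers $\epsilon_s>0$, nonincreasing in $s\ge3$, and numbers $A_s$, nondecreasing in $s$, with the following property. Let $U$ solve \eqref{op}, let $\tilde U$ solve it up to a residual $F$, and let $\|U\|_s\le\epsilon_s$ and $\|\tilde U\|_{s+1}\le\epsilon_s$ on $[t_0,t]$. Then
\begin{equation}\label{diff}
\|(U-\tilde U)(t)\|_s\le A_se^{A_s(t-t_0)}\|(U-\tilde U)(t_0)\|_s+A_s\int_{t_0}^te^{A_s(t-t')}\|F(t')\|_s\,dt' .
\end{equation}
The rate $A_s$ may be far larger than that of any growing mode.

\sub{2.4}{Null geodesics}
We parametrize null geodesics by $t$ and denote by $\xi(t)$ the parallel covector dual to the affine tangent.

\begin{lemma}\label{L1}
For every null geodesic in $[0,\tau]\times\Sigma$,
\begin{equation}\label{geo}
|\xi(\tau)|\le C|\xi(0)|,\qquad \|\cP\|\le C(1+\tau)^4\Bigl(\frac{|\xi(0)|}{|\xi(\tau)|}\Bigr)^2 ,
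\end{equation}
where $\cP$ is parallel transport from $t=0$ to $t=\tau$ on tensors of rank at most two. The constant is independent of the geodesic and of $\tau$.
\end{lemma}

\begin{proof}
The quantities $\xi_v,\xi_\varphi,\mathcal K$ are conserved. Fix $R$ so large that $\partial_t$ is uniformly timelike for $r\ge R$. There $|\xi|\le C|\xi_v|$, so the first inequality holds if the geodesic ends in $r\ge R$. If it does not, we may start from the last time at which $r\ge R$. It thus suffices to treat segments contained in $r\le R$.

On such a segment $|\xi|$ is comparable to $|\xi_r|+J$, where $J=|\xi_v|+\sqrt{\mathcal K}$ is constant. Hamilton's equations for \eqref{kerr} give
\[
\dot\xi_r=-2(r-M)\xi_r^2+O(J|\xi_r|),\qquad \dot t=4Mr\,\xi_r+O(J).
\]
Since $r\ge r_0>M$, the function $|\xi_r|$ decreases in $t$ whenever $|\xi_r|>CJ$; this is the red-shift effect. The first inequality follows. The second is deduced from it in subsection 4.1.
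\end{proof}

\sub{2.5}{Weakly convergent data}
Let $O\subset\R^4$ be open and let $u_n\rightharpoonup0$ in $H^s_{\rm loc}(O)$ be vector valued. We use the theorem of G\'erard \cite{Ge} and Tartar \cite{Ta}. After passing to a subsequence, there is a nonnegative Hermitian matrix-valued Radon measure $\nu$ on $O\times S^3$ such that
\[
(Qu_n,u_n)_{L^2}\to\nu[q]:=\int\mathrm{tr}\,(q\,d\nu).
\]
Here $Q$ is any classical pseudodifferential operator of order $2s$ with compactly supported kernel, and $q$ is its homogeneous principal symbol.

\begin{lemma}\label{L2}
Let $s\ge3$ and $j\in\{0,1,2\}$. There is a constant $C$, independent of $\tau\ge0$, such that $U_n\rightharpoonup0$ in $\cH^s$ implies
\[
\limsup_n\|e^{\tau\cL_j}U_n\|_s\le C(1+\tau)^4\limsup_n\|U_n\|_s .
\]
\end{lemma}

\begin{proof}
By \eqref{dod} we may assume $\tau\ge4$. Use a cut-off function of $|x|/R$ to split $U_n$ into parts supported in $|x|\le2R$ and $|x|\ge R$. Both tend weakly to zero and are bounded by $C\|U_n\|_s$, uniformly in large $R$. For $R=R(\tau)$ large, the second part is amplified by at most $C(1+\tau)$; see subsection 4.2. So we may assume that the $U_n$ are supported in a fixed ball and, by density, that they are smooth.

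The solutions $u_n$ then tend weakly to zero in $H^s(O)$, where $O=(0,\tau)\times\{r>r_0\}$, and vanish for large $|x|$ uniformly in $n$. Pass to a subsequence which realizes the upper limit on the left and has a measure $\nu$. Since $P_ju_n=0$, this measure is supported where $p:=\hat g^{-1}(\xi,\xi)=0$.

On components, write $\hat\nabla_\alpha=\partial_\alpha+\Gamma_\alpha$ and put $B=2\hat g^{\alpha\beta}\Gamma_\alpha\xi_\beta$. Because $\det\hat g=-1$, we have
\[
P_j=\partial_\alpha\hat g^{\alpha\beta}\partial_\beta+iB(x,D)+\text{terms of order }0 .
\]
If $Q$ has order $2s-1$, then $((QP_j-P_j^*Q)u_n,u_n)_{L^2}=0$. Letting $n\to\infty$, we get
\begin{equation}\label{inv}
\nu\bigl[H_pq-qB-B^Tq\bigr]=0,
\end{equation}
where $H_p$ is the Hamilton vector field of $p$. Parallel transport along $H_p$ is the equation $\dot Y=-BY$. So the expression in brackets is the covariant derivative of the form $q$ along the geodesic flow.

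On the null cone $|H_pt|$ is comparable to $|\xi|$. Let $\Psi_{\tau'}$ be the flow of $H_p/H_pt$ on this cone, and $\cP_{\tau'}$ the associated parallel transport. Choose $\chi\in C_c^\infty((\tau-3,\tau)\times\{r>r_0\})$ with $0\le\chi\le1$, equal to $1$ on the supports of all $u_n$ within $[\tau-2,\tau-1]\times\{r\ge r(1)\}$. Put
\[
q=\chi\,\mathrm{sgn}(H_pt)\,|\xi|^{2s-1}I,\qquad q_{\tau'}=\cP_{\tau'}^T(q\circ\Psi_{\tau'})\cP_{\tau'},\qquad 0\le\tau'\le\tau-3 .
\]
Backward null geodesics have bounded speed and do not approach $r=r_0$. Hence the $q_{\tau'}$ are smooth and compactly supported over $O$; we extend them smoothly and homogeneously off the cone. By \eqref{inv}, the number $\nu[(H_pt)q_{\tau'}]$ does not depend on $\tau'$. Since $2s-1\ge4$, Lemma~\ref{L1} gives
\[
\|q_{\tau-3}\|\le C(1+\tau)^8|\xi|^{2s-1}\quad\text{on the cone}.
\]
Moreover, $q_{\tau-3}$ is supported in $0<t<3$. Using \eqref{dod} at both ends of the time interval, and Rellich's theorem for the derivatives of order less than $s$, we obtain
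\begin{align*}
\lim_n\|e^{\tau\cL_j}U_n\|_s^2&\le C\limsup_n\int_{\tau-2}^{\tau-1}\|e^{t\cL_j}U_n\|_{s;\,r\ge r(1)}^2\,dt\\
&\le C\nu[(H_pt)q]=C\nu[(H_pt)q_{\tau-3}]\\
&\le C(1+\tau)^8\limsup_n\|u_n\|^2_{H^s((0,3)\times\Sigma)}\le C(1+\tau)^8\limsup_n\|U_n\|_s^2 .
\end{align*}
None of the constants depends on $\tau$ or on the size of the ball.
\end{proof}

\sub{2.6}{The growth bounds}
We recall a fact about a general $C_0$--semigroup \cite[Corollary IV.2.11]{EN}. Its essential growth bound is $\inf_{t>0}t^{-1}\ln\|e^{t\cL}\|_{\rm ess}$, where $\|\cdot\|_{\rm ess}$ is the distance from the compact operators. The growth bound is the maximum of this number and the spectral bound. For every $b$ larger than the essential growth bound, the spectrum in $\Re\sigma\ge b$ is finite and its spectral projection has finite rank.

\begin{theorem}\label{T1}
Let $s\ge3$ and $j\in\{0,1,2\}$. For each $b>0$, the spectrum of $\cL_j$ in $\{\Re\sigma\ge b\}$ consists of finitely many eigenvalues of finite algebraic multiplicity. They do not depend on $s$, and their eigenfunctions belong to $\cH^\infty$. Let $\Lambda_j$ be the largest real part of an eigenvalue in $\{\Re\sigma>0\}$, or $0$ if there is none. Then
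\begin{equation}\label{growth}
\|e^{t\cL_j}U\|_s\le C_{s,b}\,e^{bt}\|U\|_s\qquad\text{for all }b>\Lambda_j,\ t\ge0 .
\end{equation}
\end{theorem}

\begin{proof}
Let $\Pi_n$ be orthogonal projections of finite rank increasing to the identity of $\cH^s$. Unit vectors $U_n\in\ker\Pi_n$ tend weakly to zero. By Lemma~\ref{L2},
\[
\limsup_n\|e^{\tau\cL_j}(I-\Pi_n)\|\le C(1+\tau)^4 .
\]
Thus $e^{\tau\cL_j}$ is a compact operator plus an operator of polynomially bounded norm, and the essential growth bound is at most $0$. This proves everything except the independence of $s$.

The resolvents on $\cH^s$ and $\cH^{s+1}$ agree on $\cH^{s+1}$ for large $\Re\sigma$. By meromorphic continuation they agree for $\Re\sigma>0$, and so do the spectral projections. These have finite rank and $\cH^{s+1}$ is dense in $\cH^s$, so their ranges coincide.
\end{proof}

\sub{2.7}{The spectra in the right half-plane}
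For $j=1,2$ we use the following form of the mode stability theorem of \cite{AHW}; for small $a$ see \cite{HHV}.

\smallskip\noindent
{\it Let $|a|<M$, $j\in\{1,2\}$ and $\Re\sigma>0$. For each $F\in C_c^\infty(\Sigma)$, the equation $P_j(e^{\sigma t}\psi)=e^{\sigma t}F$ has a smooth solution $\psi$ which decays exponentially with all its derivatives.}

\smallskip\noindent
In those papers the result is the invertibility of the Fourier transformed one-form wave operator and gauge-fixed Einstein operator, on polynomially weighted Sobolev spaces of any high order. Their time function $t_*$ is regular at the horizon and satisfies $t_*-t=-r+O(\ln r)$ at infinity. The factor $e^{\sigma(t_*-t)}$ turns their polynomial bounds into exponential decay. The position of the inner boundary is immaterial, because the transformed equation is hyperbolic in $r$ for $r_-<r<r_+$.

It follows that the range of $\sigma-\cL_j$ contains all smooth compactly supported pairs. By Theorem~\ref{T1} this operator is Fredholm of index zero, so it is invertible. Hence
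\begin{equation}\label{stab}
\Lambda_1=\Lambda_2=0 .
\end{equation}
The scalar operator behaves differently.

\begin{theorem}\label{T2}
Let $0<a<M$ and $\mu>0$, and let $m$ be an integer with $am>(r_+^2+a^2)\mu$. Then $\cL_0$ has infinitely many eigenvalues with positive real part, accumulating at $-i\mu$, whose eigenfunctions are proportional to $e^{im\varphi}$. In particular, $\Lambda_0>0$.
\end{theorem}

The proof is a separate ODE argument, given in subsections 4.4--4.7.

\section{Nonlinear instability of the Kerr solution}

From now on $\Lambda=\Lambda_0>0$. In \eqref{main1} below, the norm of a function $w(t)$ means that of the pair $(w,\partial_tw)(t)$.

\begin{theorem}\label{T3}
Let $0<a<M$ and $\mu>0$. There exist a nonzero solution $e^{\sigma t}\psi$ of $P_0u=0$ with $\Re\sigma=\Lambda$, a number $\eta>0$, and a smooth solution $(g,\phi)$ of \eqref{EKG} on $(-\infty,0]\times\Sigma$ such that, for all $s$ and all $t\le0$,
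\begin{align}
\|(g-\hat g)(t)\|_s+\|\phi(t)-\Re(e^{\sigma t}\psi)\|_s&\le C_se^{2\Lambda t},\label{main1}\\
\|e^{\eta r}U(t)\|_s&\le C_se^{\Lambda t},\label{main2}
\end{align}
where $U=(u,\partial_tu)$ and $u=(g-\hat g,\phi)$.

Consequently the Kerr solution is unstable in the following sense. There is $\epsilon>0$ such that, for every $s$ and every $\delta\in(0,1)$, there are smooth data on $\Sigma$ which satisfy the constraints and differ from the Kerr data by at most $\delta$ in the norm $\|e^{\eta r}\cdot\|_s$. Their future development contains a point $\mathsf p$ with $r(\mathsf p)>r_+$, reached after a time at most $\Lambda^{-1}\ln(1/\delta)+C_s$, at which
\[
|\phi(\mathsf p)|\ge\epsilon\qquad\text{and}\qquad \Ric(g)\ \text{has an eigenvalue}\ \ge\tfrac12\mu^2\epsilon^2 .
\]
\end{theorem}

The proof takes six steps. We write $V\in\cO(b)$ if $V$ is a continuous map from some half-line $(-\infty,t_*]$ into $\cH^\infty$ and $\|V(t)\|_s\le C_se^{bt}$ there for every $s$.

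\sub{3.1}{The fastest mode}
By Theorems \ref{T1} and \ref{T2}, $\cL_0$ has an eigenvalue $\sigma$ with $\Re\sigma=\Lambda$ and an eigenfunction $U_*=(\psi,\sigma\psi)\in\cH^\infty$. If $\sigma$ is real, we take $\psi$ real.

The function $\psi$ does not vanish identically in $r>r_+$. Otherwise it would vanish to infinite order at $r=r_+$, so that $\|U_*\|_{3;\,r\ge r(\tau)}=O(e^{-N\tau})$ for every $N$. This would contradict \eqref{dod}, since $e^{\tau\cL_0}U_*=e^{\sigma\tau}U_*$.

Let $U^1(t)$ have metric component $0$ and scalar component $\Re(e^{\sigma t}U_*)$. Then $U^1\in\cO(\Lambda)$ solves $dU^1/dt=\cL U^1$. By \eqref{growth} and \eqref{stab},
\begin{equation}\label{32}
\|e^{t\cL}\|_{\cH^s\to\cH^s}\le C_se^{3\Lambda t/2}\qquad(s\ge3).
\end{equation}

\sub{3.2}{Approximate solutions}
Put $U^0=0$ and
\[
U^{k+1}(t)=U^1(t)+\int_{-\infty}^te^{(t-t')\cL}\,\cN(U^k(t'))\,dt'\qquad(k\ge1).
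\]
By \eqref{32}, the integral operator maps $\cO(b)$ into itself for $b\ge2\Lambda$. Induction with \eqref{N} gives
\begin{equation}\label{iter}
U^k\in\cO(\Lambda),\qquad U^{k+1}-U^k\in\cO((k+1)\Lambda).
\end{equation}
Each step loses a derivative and may shorten the half-line. Neither matters, since $U^1$ is smooth and only finitely many steps are used at a time. The residual of $U^k$ in \eqref{op} is
\[
F^k=\cN(U^{k-1})-\cN(U^k)\in\cO((k+1)\Lambda).
\]

\sub{3.3}{An exact solution of the reduced equations}
Fix $s\ge4$ and choose $k=k(s)$, nondecreasing in $s$, with $k\Lambda>A_s$. Then there is $t_s$ such that, for $t\le t_s$,
\[
\|U^k(t)\|_{s+1}\le\frac{\epsilon_s}3,\qquad
A_s\int_{-\infty}^te^{A_s(t-t')}\|F^k(t')\|_s\,dt'\le Ce^{(k+1)\Lambda t}\le\frac{\epsilon_s}3 .
\]
Let $V_n$ solve \eqref{op} with $V_n(-n)=U^k(-n)$. By \eqref{diff} and continuity, $V_n$ exists on $[-n,t_s]$ and satisfies there
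\begin{equation}\label{Vn}
\|V_n(t)-U^k(t)\|_s\le Ce^{(k+1)\Lambda t}.
\end{equation}
For $n'>n$, estimate \eqref{diff} with index $s-1$ gives
\[
\|V_{n'}(t)-V_n(t)\|_{s-1}\le Ce^{A_s(t+n)}e^{-(k+1)\Lambda n}\to0\qquad(n\to\infty).
\]
The limit $U_{(s)}$ solves \eqref{op} on $(-\infty,t_s]$ and satisfies \eqref{Vn}.

By \eqref{iter} and \eqref{Vn}, $\|U_{(s)}-U_{(4)}\|_3=O(e^{bt})$ with $b=(k(4)+1)\Lambda>A_3$. Letting $t_0\to-\infty$ in \eqref{diff} with index $3$, we see that the two solutions coincide on a half-line. By persistence of regularity, $U:=U_{(4)}$ is smooth on $(-\infty,t_4]$, and
\begin{equation}\label{U}
U-U^1\in\cO(2\Lambda).
\end{equation}

\sub{3.4}{The gauge condition}
Let $Y=(W,\partial_tW)$. Then $Y\in\cO(\Lambda)$. By \eqref{Weq} and \eqref{U},
\[
\frac{dY}{dt}=\cL_1Y+\mathcal B(t)Y,\qquad \|\mathcal B(t)Y\|_s\le C_se^{\Lambda t}\|Y\|_{s+1}.
\]
By \eqref{growth} and \eqref{stab}, $\|e^{t\cL_1}\|\le C_se^{\Lambda t/2}$. The initial term in Duhamel's formula therefore disappears as the initial time tends to $-\infty$, and
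\[
Y(t)=\int_{-\infty}^te^{(t-t')\cL_1}\mathcal B(t')Y(t')\,dt' .
\]
Thus $Y\in\cO(b)$ with $b\ge\Lambda$ implies $Y\in\cO(b+\Lambda)$. Hence $Y\in\cO(b)$ for every $b$.

On the other hand, the basic energy inequality for the linear wave equation \eqref{Weq} gives $\|Y(t)\|_1\le Ce^{C(t-t_0)}\|Y(t_0)\|_1$ with a fixed $C$. Letting $t_0\to-\infty$, we obtain $W=0$. So $(g,\phi)$ solves \eqref{EKG}, and every slice $t=\mathrm{const}$ satisfies the constraints.

\sub{3.5}{Decay at spatial infinity}
Subsection 4.3 shows that $\|e^{2\eta r}U(t)\|_1\le Ce^{\Lambda t}$ for some $\eta>0$ and all sufficiently negative $t$. Interpolate between $\cH^1$ and $\cH^{2s-1}$ on shells of unit width, and sum by the Cauchy--Schwarz inequality. This gives
\[
\|e^{\eta r}U\|_s^2\le C\|e^{2\eta r}U\|_1\|U\|_{2s-1}\le C_se^{2\Lambda t}.
\]
We now translate time so that this estimate and \eqref{U} hold on $(-\infty,0]$. The translation only multiplies $\psi$ by a nonzero constant. This proves \eqref{main1} and \eqref{main2}.

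\sub{3.6}{End of the proof}
By step 3.1 there is a point $x_*$ with $r(x_*)>r_+$ and $\psi(x_*)\ne0$. There are arbitrarily negative times at which $|\Re(e^{\sigma t}\psi(x_*))|=e^{\Lambda t}|\psi(x_*)|$. By \eqref{main1}, we can fix one of them, $t_*$, with $\epsilon:=|\phi(t_*,x_*)|>0$. Put $\mathsf p=(t_*,x_*)$. By \eqref{EKG}, each nonzero vector at $\mathsf p$ annihilated by $d\phi$ is an eigenvector of the Ricci tensor, with eigenvalue $\frac12\mu^2\epsilon^2$.

Given $s$ and $\delta$, take the data induced on $t=-T$, where $T=\Lambda^{-1}\ln(1/\delta)+C_s'$. For $C_s'$ large we have $-T<t_*$, and by \eqref{main2} these data are $\delta$-close to the Kerr data. No causal curve enters through $r=r_0$, and propagation speeds are bounded. Hence $[-T,0]\times\Sigma$ lies in the future development of the data. It contains $\mathsf p$, and neither $\mathsf p$ nor $\epsilon$ depends on $s$ or $\delta$. \hfill$\square$

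\medskip
The point $\mathsf p$ can be chosen visible from any prescribed radius $R$. Indeed, $x_*$ is joined to $\{r=R\}$ by a future timelike curve of $\hat g$, and its translates to the far past are timelike for $g$. It suffices to take $t_*$ sufficiently negative.

\section{Appendix}

\sub{4.1}{The second inequality in \eqref{geo}}
Let $n$ be the future unit normal of the slices, and let $D$ be the covariant derivative along the geodesic with respect to $t$. Write the future affine tangent as $e(t)\,l$, where $l=n+\hat n$ and $\hat n$ is a unit vector tangent to the slice. Then $e$ is comparable to $|\xi|$, and $Dl=-(\dot e/e)l$.

Put $\underline l=n-\hat n$ and complete $l,\underline l$ to a null frame by orthonormal vectors $e_1,e_2$. The numbers $c_A=\hat g(e_A,Dn)$ are uniformly bounded. For some antisymmetric matrix $\Omega$,
\[
De_A=\Omega_{AB}e_B+c_Al,\qquad D\underline l=(\dot e/e)\underline l+2c_Ae_A .
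\]
The components of a parallel vector $Y=Y_+l+Y_Ae_A+Y_-\underline l$ therefore satisfy
\[
\frac d{dt}(eY_-)=0,\qquad \dot Y_A=\Omega_{AB}Y_B-2c_AY_-,\qquad \frac d{dt}\frac{Y_+}e=-\frac{c_AY_A}e .
\]
Let $|Y(0)|=1$ and $\rho=e(0)/e(\tau)$. By the first inequality in \eqref{geo}, $e(\tau)\le Ce(t)$ for $0\le t\le\tau$, and in particular $\rho\ge c$. Integrating the three equations in turn gives
\[
|Y_-(t)|\le C\rho,\qquad |Y_A(t)|\le C(1+\tau)\rho,\qquad |Y_+(\tau)|\le C(1+\tau)^2\rho .
\]
This bounds the transport of vectors. The bound for tensors of rank at most two follows by taking products.

\sub{4.2}{Solutions supported far away}
Let $P_ju=0$, and let $u$ vanish for $r\le R$ and $0\le t\le\tau$. Consider the density
\begin{equation}\label{dens}
\mathsf e[u]=-\hat g^{tt}|\partial_tu|^2+\hat g^{ik}\partial_iu\cdot\partial_k\bar u+b^2|u|^2 ,
\end{equation}
with $b=\mu$ if $j=0$ and $b=(1+\tau)^{-1}$ otherwise. It is positive definite for large $r$. Put $E=\sum_{|\beta|\le s-1}\int\mathsf e[\partial_x^\beta u]\,dx$.

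All coefficients of $P_j$ differ from the flat ones by $O(R^{-1})$, together with their derivatives. Multiplying the differentiated equations by $\partial_t\partial_x^\beta\bar u$, we get
\[
E'\le\bigl((1+\tau)^{-1}+C_\tau R^{-1}\bigr)E .
\]
For large $R$ this gives $E(\tau)\le CE(0)$, and so $\|U(\tau)\|_s\le C(1+\tau)\|U(0)\|_s$. By finite speed of propagation, this applies to all data supported sufficiently far out.

\sub{4.3}{The weighted estimate in step 3.5}
The solution $u=(h,\phi)$ satisfies
\[
g^{\alpha\beta}\partial_\alpha\partial_\beta u=(0,\mu^2\phi)+O\bigl((r^{-1}+\|U\|_3)(|u|+|\partial u|)\bigr).
\]
Use the density \eqref{dens} with $g$ in place of $\hat g$. Take $b=\mu$ for $\phi$, and a small $b>0$ for $h$. Let $\zeta(r)\ge0$ be a smooth function, equal to $0$ for $r\le R$ and to $1$ for $r\ge R+1$. For $L>R+1$ put
\[
E_L=\int\zeta\,e^{4\eta\min(r,L)}\,\mathsf e[u]\,dx .
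\]
The energy identity gives
\[
E_L'\le\bigl(Cb+C\eta+C_b(R^{-1}+\|U\|_3)\bigr)E_L+C_R\|U\|_1^2 ,
\]
with constants independent of $L$. Choose $b$ and $\eta$ small, then $R$ large, and then $t$ so negative that the bracket is at most $\Lambda$.

Since $E_L(t)\le C_Le^{2\Lambda t}$, we may integrate from $-\infty$. We obtain $E_L(t)\le Ce^{2\Lambda t}$ with $C$ independent of $L$. Letting $L\to\infty$ gives $\|e^{2\eta r}U(t)\|_1\le Ce^{\Lambda t}$.

\sub{4.4}{Proof of Theorem \ref{T2}: separation of variables}
Fix $m$ as in the theorem. We look for solutions
\[
u=e^{-i\omega v+im\varphi}\,\Theta(\theta)\,X(r)
\]
with $\omega$ in a small disc $\mathcal D$ centred at $\mu$. The angular number $\ell$ will be large, and all constants below are independent of $\ell$.

The mechanism is the one proposed in \cite{ZE,De}: a bound state far from the hole is coupled to the horizon through a barrier. The barrier will have strength at least $\ell^\ell$, while every other quantity is controlled up to a factor $e^{C\ell}$.

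The angular operator
\[
-\frac1{\sin\theta}\partial_\theta\sin\theta\,\partial_\theta+\Bigl(a\omega\sin\theta-\frac m{\sin\theta}\Bigr)^2+\mu^2a^2\cos^2\theta
\]
is a bounded holomorphic perturbation of the associated Legendre operator. For large $\ell$ it has a simple eigenvalue $\lambda(\omega)=\ell(\ell+1)+O(1)$, holomorphic for $|\omega-\mu|<1$ and real for real $\omega$ \cite[Chapter VII]{Ka}. Let $\Theta$ be the eigenfunction. Then $\Theta e^{im\varphi}$ is smooth on the sphere. With $K=(r^2+a^2)\omega-am$, the radial equation is
\begin{equation}\label{X}
(\Delta X')'-2iKX'=(\lambda+\mu^2r^2+iK')X .
\end{equation}
Fix $r_1\ge r_++1$, to be chosen below. For $r>r_+$ set
\[
r=M+\sqrt{M^2-a^2}\,\cosh y,\qquad f=\Delta^{1/4}\exp\Bigl(-i\int_{r_1}^r\frac K\Delta\,dr\Bigr)X .
\]
Then \eqref{X} becomes
\begin{equation}\label{f}
f_{yy}=Qf,\qquad Q=\lambda+\mu^2r^2-\frac{K^2}\Delta+\frac14-\frac1{4\sinh^2y}.
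\end{equation}
For $r\ge r_++1$ and $|\omega-\mu|<1$ we have, uniformly,
\begin{equation}\label{Q}
Q=\ell(\ell+1)+(\mu^2-\omega^2)r^2-2M\omega^2r+O(1).
\end{equation}
The remainder is holomorphic in $\omega$. By Cauchy's estimate we can therefore fix $r_1$ so large, and $\mathcal D$ so small, that
\begin{equation}\label{mono}
\Re\partial_\omega Q\le-cr^2\qquad\text{for }r\ge r_1,\ \omega\in\mathcal D .
\end{equation}
Let $y_1$ correspond to $r_1$.

\sub{4.5}{The solution regular at the horizon}
Put $\mathcal E=\exp(-2i\int_{r_1}^rK/\Delta\,dr)$. On $(r_+,r_1]$, the modulus $|\mathcal E|$ is comparable to $(r-r_+)^\gamma$, where $\gamma=2\,\Im K(r_+)/(r_+-r_-)$. We shrink $\mathcal D$ so that $|\gamma|\le\frac12$ and $\Re K(r_+)\le-c$. The latter is possible by the choice of $m$.

By the Frobenius theory, \eqref{X} has a solution $X_H$, analytic for $r>r_-$, with $X_H(r_+)=1$. It satisfies
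\[
X_H'(r)=\frac1{\Delta\mathcal E}\int_{r_+}^r\mathcal E\,(\lambda+\mu^2r^2+iK')X_H\,dr .
\]
The $n$-th term of the Neumann series for this equation is bounded on $[r_+,r_1]$ by $(C\ell^2)^n(r-r_+)^n/(n!)^2$. Let $f_H$ be the corresponding solution of \eqref{f}, and put $(\alpha_H,\beta_H)=(f_H,\partial_yf_H)(y_1)$. It follows that $\alpha_H$ and $\beta_H$ are holomorphic in $\mathcal D$, and
\begin{equation}\label{H1}
|\alpha_H|+|\beta_H|\le e^{C\ell}.
\end{equation}
For real $\omega$, the quantity $\Im(\bar f_H\partial_yf_H)$ is constant in $y$, and it equals $\Im(\Delta X_H'\bar X_H)-K|X_H|^2$. Letting $r\to r_+$, we get
\begin{equation}\label{H2}
\Im(\beta_H\bar\alpha_H)=-K(r_+)\ge c\qquad(\omega\in\mathcal D\cap\R).
\end{equation}
This sign expresses superradiance.

\sub{4.6}{The solution decaying at infinity}
Put $Z=M\mu^2$, $\kappa=\ell^2(\mu^2-\omega^2)$ and $z=r/\ell^2$. Let $I_\ell$ be the interval of those $\omega>0$ for which $Z^2/2\le\kappa\le2Z^2$. In the complex $\ell^{-3}$-neighbourhood of $I_\ell$, formula \eqref{Q} reads
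\begin{equation}\label{Q2}
Q=\ell^2(1-2Zz+\kappa z^2)+O(\ell+z).
\end{equation}
Let $y_2$ and $y_3$ correspond to $z=1/(4Z)$ and $z=16/Z$. Then $y_3-y_2=O(1)$, and for large $\ell$
\[
G:=e^{\ell(y_3-y_1)}\ge\ell^\ell .
\]

On $[y_3,\infty)$, both $\Re Q$ and $|Q|$ are comparable to $\ell^2z^2$. By the Lax--Milgram lemma, \eqref{f} has a unique solution $f$ with $f(y_3)=1$ and finite energy $\int_{y_3}^\infty(|f_y|^2+|Q||f|^2)\,dy$. It is holomorphic in $\omega$ and real for real $\omega$. Comparison with a test function supported in $[y_3,y_3+1]$ shows that its energy is $O(\ell^2)$. Integration by parts, together with $1\le2\|f\|_{L^2}\|f_y\|_{L^2}$, then gives
\begin{equation}\label{f3}
|f_y(y_3)|\le C\ell^2,\qquad \int_{y_3}^\infty|f|^2\,dy\ge c\,\ell^{-2}.
\end{equation}
Continue $f$ to $[y_1,\infty)$ and put $(\alpha,\beta)=(f,f_y)(y_1)$.

On $[y_1,y_3]$ we have $|Q-\ell^2|\le C(\ell+r)$ and $\int(1+r/\ell)\,dy\le C\ell$. The first order system for $(f,f_y/\ell)$ has a matrix of norm at most $\ell+C(1+r/\ell)$. Gronwall's inequality yields
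\begin{equation}\label{up}
|\alpha|+|\beta|\le e^{C\ell}G,\qquad |f(y_2)|+|f_y(y_2)|\le e^{C\ell}.
\end{equation}
Green's formula gives
\begin{equation}\label{sign}
\Im(\beta\bar\alpha)=-\int_{y_1}^\infty\Im Q\,|f|^2\,dy .
\end{equation}
Since $Q$ is real for real $\omega$, \eqref{mono} shows that this number has the same sign as $\Im\omega$.

Next we find $\omega_0\in I_\ell$ with $\alpha(\omega_0)=0$. For $\kappa=2Z^2$, formula \eqref{Q2} shows that $Q>0$ on $[y_1,\infty)$, so $f$ has no zero there. For $\kappa=Z^2/2$, we have $Q\le-\ell^2/2$ on a $y$-interval of fixed length around $z=2/Z$. By Sturm's theorem, $f$ then has a zero in $(y_1,y_3)$. The zeros of $f$ are simple, and $f(y_3)=1$. As $\omega$ crosses $I_\ell$, a zero must therefore pass through $y_1$.

Take $\omega=\omega_0$. On $[y_1,y_2]$ we have $Q>0$, so $f$ and $f_y$ have the sign of $\beta$. Hence $w=|f|+|f_y|/\ell$ satisfies
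\[
w_y\ge\bigl(\ell-C(1+r/\ell)\bigr)w .
\]
Integrating this inequality and using \eqref{up}, we obtain
\begin{equation}\label{small}
|\beta(\omega_0)|\le e^{C\ell}G^{-1}.
\end{equation}
Differentiating \eqref{f} in $\omega$ and applying Green's formula gives $\beta\,\partial_\omega\alpha=\int_{y_1}^\infty\partial_\omega Q\,f^2\,dy$ at $\omega_0$. By \eqref{mono}, \eqref{f3} and \eqref{small},
\begin{equation}\label{large}
|\partial_\omega\alpha(\omega_0)|\ge e^{-C\ell}G .
\end{equation}

\sub{4.7}{Matching}
The Wronskian $\cW=\alpha_H\beta-\beta_H\alpha$ is holomorphic for $|\omega-\omega_0|<\ell^{-3}$. By \eqref{H1} and \eqref{up} it is bounded there by $e^{C\ell}G$. By \eqref{small}, $|\cW(\omega_0)|\le e^{C\ell}G^{-1}$.

At $\omega_0$ the derivatives $\partial_\omega\alpha$ and $\partial_\omega\beta$ are real. So \eqref{H1}, \eqref{H2} and \eqref{large} give
\[
|\alpha_H\,\partial_\omega\beta-\beta_H\,\partial_\omega\alpha|\ge\frac{\Im(\beta_H\bar\alpha_H)\,|\partial_\omega\alpha|}{|\alpha_H|}\ge e^{-C\ell}G .
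\]
The remaining term $\beta\,\partial_\omega\alpha_H$ of $\partial_\omega\cW(\omega_0)$ is at most $e^{C\ell}G^{-1}$ in modulus. Hence $|\partial_\omega\cW(\omega_0)|\ge e^{-C\ell}G$.

On the circle $|\omega-\omega_0|=G^{-1}$, the linear term in the Taylor expansion of $\cW$ thus has modulus at least $e^{-C\ell}$. By Cauchy's estimate, the other terms together are at most $e^{C\ell}G^{-1}$. Since $G\ge\ell^\ell$, Rouch\'e's theorem gives a zero $\omega_\ell$ of $\cW$ inside this circle when $\ell$ is large.

At $\omega_\ell$ we still have $\Im(\beta_H\bar\alpha_H)\ge c-e^{C\ell}G^{-1}>0$. Also $(\alpha,\beta)$ is a nonzero multiple of $(\alpha_H,\beta_H)$. Therefore $\Im(\beta\bar\alpha)>0$, and \eqref{sign} shows that $\Im\omega_\ell>0$.

The resulting solution is $u=e^{-i\omega_\ell t}\psi$, with $\psi=e^{-i\omega_\ell r+im\varphi}\,\Theta X_H$. It is smooth on $\Sigma$. At infinity, \eqref{X} has an irregular singular point of rank one, and $\Re(\mu^2-\omega_\ell^2)>0$. So the finite energy solution $f$ decays exponentially in $r$, with all derivatives. The radial factor of $\psi$ differs from $f$ only by a factor of polynomial growth, and hence $\psi$ decays in the same way. Thus $-i\omega_\ell$ is an eigenvalue of $\cL_0$ with positive real part. Since $\omega_\ell\to\mu$, Theorem~\ref{T2} follows. \hfill$\square$

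\end{document}
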